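\documentclass[oneside,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\newtheorem{prop}{Proposition}
\numberwithin{prop}{section}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{rem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\EQ}{\mathbb{E}_{\mathbb Q}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\EQM}{E^{\rm QM}}
\newcommand{\EGP}{E^{\rm GP}}
\newcommand{\ENeu}{E^{\rm Neu}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
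\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\bf Bosons in a Trap at Fixed Density:\\ Condensation of Excited and\\ Rotating States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known proofs of Bose-Einstein condensation for a dilute gas in the
thermodynamic limit rest on the positivity of the ground state or of the heat
kernel. We prove that low energy alone is sufficient. In a trapped gas of fixed
small density and radius $L$, every state whose energy per particle exceeds the
minimum by at most $M/L^2$ has a condensate of at least ${\rm const.}\,M^{-3/2}N$
particles, and this is optimal. For the slowly rotating gas, where positivity is
lost, we show that Gross-Pitaevskii theory gives the energy of rotation and the
complex condensate wave function, with the thermodynamic limit taken before the
dilute limit.
\end{abstract}

\section{Introduction}

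Trapped Bose gases are routinely stirred, rotated and set into oscillation, and
they are then still described by a single complex function, the condensate wave
function of Gross-Pitaevskii (GP) theory. The rigorous derivation of this theory
began with the work of Lieb, Seiringer and Yngvason \cite{LSY}. In the limit
they introduced, where the gas parameter vanishes like $N^{-2}$, condensation
and the response to rotation are well understood \cite{LS02,LSY02,LS06,NRS}.
Condensation of low energy states has since been extended to systems whose size
is a certain power of the inverse density \cite{F,CLN,J}, and the leading order
of the energy of large rotating clouds is known \cite{BCPY}. These results use
an asymptotic formula for the ground state energy. At fixed density the error in
such a formula is proportional to $N$, whereas an energy of order $N^{1/3}$
suffices to destroy the condensate.

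Condensation at fixed density was recently proved by a different, probabilistic
method, for ground states and low temperature Gibbs states of the homogeneous
gas \cite{O1,O2,O3}. That method describes the state by a positive measure on
paths, which is not available for an excited state or a rotating gas. The
purpose of this paper is to treat arbitrary states of low energy at fixed
density, and to identify the condensate of the rotating gas.

We consider the Hamiltonian
\begin{equation}\label{ham}
H_A=\sum_{j=1}^N\Big[\big(-i\nabla_j-L^{-1}A(x_j/L)\big)^2+\rho V(x_j/L)\Big]
+\sum_{i<j}v(x_i-x_j)
\end{equation}
for $N=\rho L^3$ bosons in $\R^3$, in units where $\hbar$ and twice the mass are
equal to 1. The interaction $v\geq0$ is fixed, bounded, spherically symmetric,
supported in the unit ball, and bounded below by a positive constant near the
origin. Its scattering length is $a$. The trap $V$ is continuous, homogeneous of
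some positive order, and positive except at the origin. The vector potential $A$
is continuous, with $|A|^2\leq C(1+V)$. Uniform rotation corresponds to
$A=\Omega(-x_2,x_1,0)$. The ground state energy is denoted by $\EQM(A)$.

The {\bf thermodynamic limit} is $N\to\infty$ with $\rho$ fixed. For small
$\rho$ the density is close to $\rho\,\varrho(x/L)$, where
\begin{equation}
\varrho=(8\pi a)^{-1}[\mu-V]_+,\qquad \textstyle\int\varrho=1 .
\end{equation}
The cloud thus fills the region $LD$, with $D=\{V<\mu\}$, and the gas parameter
does {\it not} tend to zero with $1/N$.

A {\it state} is a normalized symmetric wave function $\Psi$. It may take values
in an auxiliary Hilbert space. This includes mixed states and makes no
difference to the proofs. We write $\gamma$ for its one-body density matrix,
with trace $N$, and $\|\gamma\|$ for the largest eigenvalue of $\gamma$.

\begin{thm}[Low energy implies condensation]\label{thm1}
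There are constants $c,\rho_0>0$, and for each $\rho<\rho_0$ a length $L_0$,
with the following property. If $1\leq M\leq (L/L_0)^2$, then every state with
\begin{equation}
\langle\Psi|H_0\Psi\rangle\leq \EQM(0)+MN/L^2
\end{equation}
satisfies
\begin{equation}\label{law}
\|\gamma\|\geq c\,M^{-3/2}N .
\end{equation}
\end{thm}

The bound is optimal up to the value of $c$ (Remark \ref{optimal}). Since energy
is conserved, it persists for all times under the Schr\"odinger evolution with
$H_0$. It also shows that the ground states of $H_A$ are condensed for every
$A$, with $\rho_0$ independent of $A$ (Remark \ref{fast}).

To identify the condensate we use the {\bf GP functional}. In units of $N/L^2$
it is
\[
\int\Big(|(\nabla-iA)\phi|^2+\rho L^2\big(V|\phi|^2+4\pi a|\phi|^4\big)\Big).
\]
In the thermodynamic limit the coupling $\rho L^2$ diverges. This fixes
$|\phi|^2=\varrho$ and leaves only the phase free. We therefore define the GP
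energy of rotation by
\begin{equation}\label{gp}
\EGP(A)=\min_{S}\int_D\varrho\,|\nabla S-A|^2 .
\end{equation}
The minimizer $S_A$ is unique up to a constant, and the GP wave function is
\begin{equation}
\phi_A(x)=L^{-3/2}\varrho(x/L)^{1/2}\,e^{iS_A(x/L)} .
\end{equation}

\begin{thm}[The GP energy of rotation in the thermodynamic limit]\label{thm2}
For every $A$
\begin{equation}
\lim_{\rho\to0}\,\limsup_{N\to\infty}\,
\Big|\frac{\EQM(A)-\EQM(0)}{N/L^2}-\EGP(A)\Big|=0 .
\end{equation}
\end{thm}

\begin{thm}[The GP condensate in the thermodynamic limit]\label{thm3}
For every $A$ and $\eps>0$ there are $\delta,\rho_1>0$ such that, for
$\rho<\rho_1$ and $N\geq N_0(\rho)$, every state with
$\langle\Psi|H_A\Psi\rangle\leq\EQM(A)+\delta N/L^2$ satisfies
\begin{equation}
\langle\phi_A|\gamma\phi_A\rangle\geq(1-\eps)N .
\end{equation}
\end{thm}

For $V=\sum_i\omega_i^2x_i^2$ and uniform rotation one finds
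$S_A=\Omega x_1x_2(\omega_2^2-\omega_1^2)/(\omega_1^2+\omega_2^2)$, which is the
irrotational flow responsible for the reduced moment of inertia of a trapped
condensate \cite{S}. Theorems \ref{thm2} and \ref{thm3} concern angular
velocities of order $L^{-2}$. Vortex lines are expected to appear only at
velocities larger by a factor $\ln N$, and we do not identify the condensate
there. We do not treat hard cores, and we obtain no rate of convergence in
$\rho$.

The proofs avoid any error proportional to $N$. In Section 3 we write
$\Psi=F\Phi$, where $\Phi$ is a positive function built from $\Psi$ itself. It
has a Feynman-Kac representation, and the excitation energy bounds the gradient
of $F$. In Section 4 we extract from the path measure a family of exactly
independent spins, on which $F$ depends only through their lattice divergence.
This is where Bose symmetry enters. In Section 5 the spins are flipped along
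long random routes. Open routes give condensation, and closed routes show that
the flow is irrotational. The idea of exchanging the midpoints of paths along
random routes that avoid defects, and of estimating a second moment, is taken
from \cite{O1,O2}. It goes back in turn to \cite{BPP,AMMSS,GS}. We first record
a property of \eqref{gp} that is needed at the end.

\section{The Gross-Pitaevskii Energy of Rotation}

In this section $\|\cdot\|$ is the norm of $L^2(D,\varrho\,dx)$.

\begin{lem}[Minimizer and smooth approximation]\label{helm}
The minimum in \eqref{gp}, over $S\in H^1_{\rm loc}(D)$, is attained at a
function $S_A$ that is unique up to a constant. For every $\eps>0$ there are
$S\in C_c^\infty(\R^3)$ and $\zeta\in C_c^\infty(D;\R^3)$ such that
\begin{equation}\label{Rdef}
R=A-\nabla S-\varrho^{-1}\curl\zeta
\end{equation}
satisfies $\|R\|^2+\|\nabla S-\nabla S_A\|^2+\|e^{iS}-e^{iS_A}\|^2\leq\eps$.
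\end{lem}

\begin{proof}
The set $D$ is star shaped, so the gradients are exactly the fields orthogonal
to all $\varrho^{-1}\curl\zeta$. They form a closed subspace, $\nabla S_A$ is
the projection of $A$ onto it, and $A-\nabla S_A$ is a limit of fields
$\varrho^{-1}\curl\zeta$. Since $\varrho(x)\leq\varrho(\lambda x)$ for
$\frac12\leq\lambda<1$, the dilations $Y\mapsto Y(\lambda\,\cdot)$ are uniformly
bounded, and they tend strongly to the identity as $\lambda\to1$. The function
$S_A(\lambda\,\cdot)$ is in $H^1$ on a neighborhood of $\overline D$. We obtain
$S$ by mollifying it and cutting it off.
\end{proof}

\section{Bounds for the Density}

\subsection{Conventions and the density profile}

Put $K=H_0-\EQM(0)$. The bosonic ground state energy of $H_0$ is the absolute
one, so $K\geq0$ on all functions, symmetric or not. Put $\xi=\rho^{-1/2}$. We
fix two concentric closed cubes $B\subsetneq B'\subset D$ with sides parallel to
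the axes. Constants $c,C$ depend only on $v,V,A,B,B'$ and on test functions.

Space is divided into {\it cells} $Q_x=\ell(x+[0,1)^3)$, $x\in\Z^3$, where
$\rho\ell^3=n$ is a large parameter. With $\Lambda=L/\ell$ we have
$N=n\Lambda^3$. We write $N_x$ for the number of particles in $Q_x$ and
$\varrho_x=\varrho(x/\Lambda)$. Sites and edges of $\Z^3$ are said to be in $B$
if their cells lie in $LB$, and likewise for $B'$.

Until Section 5.4 we assume that
\begin{equation}\label{budget}
\langle\Psi|K\Psi\rangle\leq\Delta:=\delta N/(r\ell)^2 ,
\end{equation}
where $\delta>0$ is fixed and $r\leq C\Lambda$ is an integer. By approximation
we may assume that $\Psi$ is smooth and has compact support. The symbol $o(1)$
refers to the iterated limit
\begin{equation}\label{order}
\text{first } r\to\infty,\qquad\text{then }\rho\to0,\qquad\text{then }n\to\infty,
\end{equation}
uniformly in $L$ and $\Psi$, with all other parameters fixed. All assertions are
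meant for parameters sufficiently far along \eqref{order}.

Let $\ENeu(k,s)$ be the ground state energy of $k$ particles in a cube of side
$s$, with Neumann conditions and no trap. We use two known results. By
\cite[Theorems 2.2 and 3.1]{LSY},
\begin{equation}\label{upperE}
\EQM(0)\leq\Big(\mu-4\pi a\int\varrho^2+o(1)\Big)\rho N .
\end{equation}
By \cite{LY} (see also \cite[Sect.~2.2]{LSSY}), for every fixed $k$,
\begin{equation}\label{LY}
\liminf_{s\to\infty}s^3\ENeu(k,s)\geq4\pi a\,k(k-1).
\end{equation}
We also need a cruder bound valid for all $k$. It is obtained by subdivision, as
in \cite{LY,O1}.

\begin{lem}[Energy in a cube]\label{cube}
$\ENeu(k,s)\geq c\,k(k-1)s^{-3}$ for all $k$ and all $s\geq1$.
\end{lem}

\begin{proof}
Choose $r_0\leq1$ such that $v\geq c$ on the ball of radius $2r_0$. On a cube of
side $s\geq r_0$, the Sobolev inequality $\|u-\bar u\|_6\leq C\|\nabla u\|_2$
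gives, for every $y$ in the cube,
\[
s^{-3}\|u\|_2^2\leq|\bar u|^2+C\|\nabla u\|_2^2\leq
C\int\big(|\nabla u|^2+v(\cdot-y)|u|^2\big).
\]
Thus $\ENeu(2,s)\geq cs^{-3}$, and by grouping the particles in pairs,
$\ENeu(k,s)\geq c(k-1)s^{-3}$. For $k\geq2$ divide the cube into $q^3$ equal
cubes, with $q=\min\{\lfloor(k/2)^{1/3}\rfloor,\lceil s/r_0\rceil\}$. If
$q<\lceil s/r_0\rceil$, the energy is at least $c(k-q^3)(q/s)^3$. Otherwise all
pairs in a small cube interact, and the energy is at least $c(k^2/q^3-k)$. Both
expressions exceed $ck^2s^{-3}$.
\end{proof}

\begin{lem}[Density profile]\label{profile}
If the expectation of $K$ in the state $|\Psi|$ is $o(\rho N)$, then
\begin{equation}
\Big\langle\sum_x|N_x-n\varrho_x|+\sum_j[V(x_j/L)-\mu]_+\Big\rangle_\Psi=o(N).
\end{equation}
\end{lem}

\begin{proof}
Impose Neumann conditions on the cells, and let $V_x$ be the minimum of
$V(\cdot/L)$ on $Q_x$. Take $C_1$ large. If $N_x>C_1n$, Lemma \ref{cube} shows
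that $Q_x$ contributes at least $(1+V_x)N_x$ to $H_0/\rho-\mu N$. Otherwise, by
\eqref{LY}, it contributes at least
\[
\frac{4\pi a}{n}\Big[(N_x-n\varrho_x)^2-(n\varrho_x)^2\Big]+[V_x-\mu]_+N_x-o(1)N_x .
\]
The terms $-4\pi an\varrho_x^2$ add up to $-4\pi aN\int\varrho^2+o(N)$. By
\eqref{upperE}, the nonnegative terms therefore have total expectation $o(N)$.
The claim follows from the Cauchy-Schwarz inequality on the $O(\Lambda^3)$ cells
with $V_x\leq\mu+1$.
\end{proof}

\subsection{The reference state}

Put $t_0=4\xi^2$ and define
\begin{equation}
\Phi'=\Delta(K+\Delta)^{-1}|\Psi|,\qquad\Phi=e^{-t_0K}\Phi',\qquad F=\Psi/\Phi .
\end{equation}
The function $\Phi$ is symmetric, strictly positive and continuously
differentiable, and $\|\Phi'\|_2\leq1$.

\begin{lem}[Gradient and entropy of $F$]\label{ref}
\begin{equation}\label{dir}
\int\Phi^2|\nabla F|^2\leq2\Delta,\qquad
\int|\Psi|^2\ln|F|^2\leq\hh:=2t_0\Delta+2 .
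\end{equation}
\end{lem}

\begin{proof}
For $u>0$, partial integration gives
\begin{equation}\label{gsr}
\langle\Psi|K\Psi\rangle=\int u^2|\nabla(\Psi/u)|^2+\int|\Psi|^2\,Ku/u .
\end{equation}
Since $(K+\Delta)\Phi\geq0$, the choice $u=\Phi$ gives the first bound. For the
second we argue as in \cite{DV}. Let $\Psi_0>0$ be the ground state of $H_0$ and
$u_t=e^{-tK}(|\Psi|+\eps\Psi_0)$. By \eqref{gsr},
$\frac d{dt}\int|\Psi|^2\ln u_t\geq-\Delta$. Letting $\eps\to0$ we get
\[
\int|\Psi|^2\ln\big(|\Psi|/e^{-tK}|\Psi|\big)\leq t\Delta .
\]
Now $\Phi=\int_0^\infty\Delta e^{-t\Delta}e^{-(t_0+t)K}|\Psi|\,dt$, and the
concavity of the logarithm completes the proof.
\end{proof}

Let $W$ be the measure of Brownian motion with generator $\nabla^2$ and Lebesgue
measure as initial distribution. On $N$-tuples of paths
$\omega_j:[-t_0,t_0]\to\R^3$, with positions $X_t$ at time $t$, define
\begin{equation}
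d\PP=\Phi'(X_{-t_0})\,\Phi'(X_{t_0})
\exp\Big(-\int_{-t_0}^{t_0}\big[\mathcal U(X_t)-\EQM(0)\big]dt\Big)\,dW^{\otimes N},
\end{equation}
where $\mathcal U$ is the total potential energy. The marginal of $X_0$ is
$\Phi^2$, so $\PP$ has mass at most 1, and
\[
d\QQ=|F(X_0)|^2\,d\PP
\]
is a probability measure with marginal $|\Psi|^2$. We write $\EE$ and $\EQ$ for
the corresponding integrals. By \eqref{dir} and Jensen's inequality,
\begin{equation}\label{entropy}
\EQ Z\leq\hh+\ln\EE e^{Z}
\end{equation}
for every random variable $Z$. Note that $\hh\leq C\delta\ell\Lambda^3/r^2$.

\subsection{Upper and lower Poisson bounds}

The next theorem is proved in Appendix A. The first part is an analogue of
Ruelle's bound on classical correlation functions \cite{R}.

\begin{thm}[Poisson bounds]\label{poisson}
If $Z\geq0$ is a function of $k$ paths restricted to $[-2\xi^2,2\xi^2]$, then
\begin{equation}\label{ruelle}
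\EE\sum_{j_1,\dots,j_k\ {\rm distinct}}Z(\omega_{j_1},\dots,\omega_{j_k})
\leq(C\rho)^k\int Z\,dW^{\otimes k}.
\end{equation}
If $G\subset LB'$ is measurable and $N_G$ is the number of particles in $G$ at
time $0$, then
\begin{equation}\label{holes}
\EE\,e^{-N_G}\leq e^{-c\rho|G|}.
\end{equation}
\end{thm}

For a function $Z\geq0$ of one path, \eqref{ruelle} implies
\begin{equation}\label{laplace}
\EE\exp\Big(\sum_jZ(\omega_j)\Big)\leq\exp\Big(C\rho\int(e^Z-1)\,dW\Big).
\end{equation}

\section{Reduction to Independent Spins}

\subsection{The construction}

We add auxiliary random variables to the paths. Their conditional law, given the
paths, is the same under $\PP$ and $\QQ$.

For an edge $e$ of $\Z^3$ let $R_e=Q_e^-\cup Q_e^+$ be the union of its two
cells, with $Q_e^+$ the one with the larger coordinate. For $s\in Q_e^-$ and
$s'\in Q_e^+$, the {\it polygon}\/ $[s,s']$ runs from $s$ parallel to $e$ until
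it is level with $s'$, and then straight to $s'$. Averaging over $s$ and $s'$ we
have, for functions $h\geq0$ and vector fields $Y$,
\begin{equation}\label{polygon}
\Av\int_{[s,s']}h\,|dy|\leq C\ell\Av_{R_e}h,\qquad
\tfrac12\Av\int_{[s,s']}Y\cdot dy=\ell\Av_{R_e}\tau_eY_e .
\end{equation}
Here $Y_e$ is the component along $e$, and $\tau_e$ is the tent function that
equals 1 on the common face of the two cells and 0 on the two faces parallel to
it. (The second leg does not contribute to the second average, by symmetry.) The
$\tau_e$ of any one direction sum to 1.

\medskip
\textit{Step 1 (Types):} Let $T=n\ell^2$, so that $T\ll\xi^2$. For $|t|\leq T$
write
\[
\omega_j(t)=(1-|t|/T)z_j+b_j(t),\qquad z_j=\omega_j(0),
\]
and let $\omega_j^z$ be the path obtained on replacing $z_j$ by $z$. Under $W$,
given $b_j$ and the path outside $(-T,T)$, the point $z_j$ is Gaussian with
variance $T$ and mean $\frac12(\omega_j(-T)+\omega_j(T))$. Let $q_j(z)$ be this
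Gaussian density multiplied by $\exp(-\rho\int_{-T}^TV(\omega_j^z/L)\,dt)$.

Each particle picks at random one of the six edges $e$ with $z_j\in R_e$. If $e$
is in $B'$, and if $\omega_j^z$ stays within distance $n^{3/4}\ell$ of $R_e$ for
all $z\in R_e$ and $|t|\leq T$, the particle is given the {\it type} $e$ with
probability $\min_{R_e}q_j/q_j(z_j)$. In all other cases it has no type. Apart
from the pair interaction, $z_j$ is then exactly uniform on $R_e$, given the type
and the rest of the path.

Call a path {\it rough} if its oscillation on $[-T,T]$ exceeds
$\frac12n^{3/4}\ell$. This has probability $o(1)$ for Brownian motion. A
particle that is not rough, and picks an edge in $B'$, gets that type with
probability $1-o(1)$.

\medskip
\textit{Step 2 (Spins and lists):} Let $n_e$ be the number of particles of type
$e$. The edge $e$ is {\it regular} if $c_0n\leq n_e\leq C_0n$, with constants to
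be chosen below. Particles whose type is a regular edge are {\it mobile}, and the
others are {\it static}. A mobile particle has {\it spin} $\sigma_j=\pm1$
according as $z_j\in Q_e^\pm$. To each cell we attach a {\it list} of
$\lceil6C_0n\rceil+1$ points. It begins with the positions $z_j$ of the mobile
particles in the cell, in the order of their labels, and it is completed by fresh
independent uniform points. The lists and spins determine the mobile $z_j$.
Apart from the pair interaction, all spins and all entries of the lists are
independent and uniform.

\medskip
\textit{Step 3 (Good edges):} Two paths {\it meet} if their distance is at most 1
at some time in $[-T,T]$. A mobile particle $j$ of type $e$ is {\it free} if the
following holds for all entries $s\in Q_e^-$, $s'\in Q_e^+$ of the lists and all
$y\in[s,s']$. The path $\omega_j^y$ meets no static path, and no path
$\omega_i^{s''}$ where $i\neq j$ is mobile and $s''\notin\{s,s'\}$ is an entry in
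one of the two cells of $i$. This condition involves neither the spins nor the
order of the lists. An edge is {\it good} if it is regular and all mobile
particles on edges sharing an endpoint with it (itself included) are free. A site
whose six edges are in $B'$ is {\it bad} if one of them is not good.

Let $\eta$ be the collection of all data except the spins on good edges, with the
mobile positions recorded only through the lists. Changing these spins, or
permuting the list at an endpoint of a good edge, moves only free particles. It
therefore does not change the interaction energy. Since $F$ is symmetric, we
arrive at the following statement.

\begin{lem}[Independent spins]\label{spins}
Under $\PP$, given $\eta$, the spins on good edges are independent and uniform.
The function $F_\eta(\sigma)=F(X_0)$ depends on them only through the numbers of
particles in the cells. The measure $\PP$ and the set of good edges are invariant
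under permutations of the list at an endpoint of a good edge.
\end{lem}

From now on `spin' means a spin on a good edge.

\subsection{Bad edges are rare}

One more variable is needed, which is not part of $\eta$. Call a polygon {\it
clear} for $j$ if no $\omega_j^y$, with $y$ on the polygon, meets the actual path
of another particle. Consider the measure on pairs (polygon, point $y$ on it)
that appears on the left of the first formula in \eqref{polygon}. For each mobile
$j$ draw a {\it test polygon} from this measure, conditioned on $y=z_j$. An edge
is {\it spoiled} if the test polygon of one of its particles is not clear.

\begin{lem}[Peierls bound]\label{peierls}
For suitable $c_0,C_0$ there is $p=o(1)$ such that, for every set $\BB$ of edges
in $B'$,
\begin{equation}\label{rare}
\PP(\text{every $e\in\BB$ is spoiled or not good})\leq p^{|\BB|}.
\end{equation}
Moreover,
\begin{equation}\label{counts}
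\EQ\sum_{e\ {\rm in}\ B'}\big|n_e\,\mathbf 1(\text{$e$ good and not spoiled})
-\tfrac13n\varrho_e\big|=o(N),
\end{equation}
where $\varrho_e$ is the value of $\varrho_x$ at an endpoint of $e$.
\end{lem}

\begin{proof}
Call a family of events, indexed by edges, {\it rare} if it obeys a bound like
\eqref{rare}. Rarity is preserved under finite unions, and under passing to the
events `this happens at an adjacent edge'. It suffices to check it for sets $\BB$
of disjoint edges. Put $G=\bigcup_{e\in\BB}R_e$.

\textit{Irregular edges.} By \eqref{laplace}, $\EE e^{N_G}\leq e^{Cn|\BB|}$, so
$n_e>C_0n$ is rare for large $C_0$. Let $N_G'$ be the number of rough particles
in $G$. Averaging over the types, and then using Cauchy-Schwarz, \eqref{holes}
and \eqref{laplace}, we get
\[
\EE\exp\Big(-\sum_{e\in\BB}n_e\Big)\leq\EE\,e^{-c(N_G-N'_G)}\leq e^{-c'n|\BB|}.
\]
Hence $n_e<c_0n$ is rare for small $c_0$.

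\textit{Wild paths.} Call a path {\it wild} if its oscillation on $[-T,T]$
exceeds $\kappa\ell$. Let $\nu(\omega)$ be the number of edges to which $\omega$
comes within distance $2n^{3/4}\ell$ in this time. By \eqref{laplace} and
translation invariance, the $\PP$-measure of the event that every $e\in\BB$ is
approached in this sense by a wild path is at most
\[
p^{|\BB|}\exp\Big(Cn|\BB|\,\mathbf E\big[\nu\,p^{-\nu};\ \text{wild}\big]\Big),
\]
where $\mathbf E$ refers to Brownian motion started uniformly in a cell. By
scaling, this expectation does not depend on $\rho$. The variable $\nu$ has all
exponential moments, because it is at most a constant (depending on $n$) times
one plus the number of successive displacements of size $\ell$. So for given $n$
and $p$ we can choose $\kappa$ such that the bound is at most $(2p)^{|\BB|}$.

\textit{Encounters.} Suppose that no wild path approaches $e$, and that $e$ is
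spoiled or carries a particle that is not free. This is witnessed by two
particles, together with a test polygon or with at most three entries. Each entry
is a fresh point or the position of some particle. All the particles involved lie
within distance $C(\kappa+n)\ell$ of $e$. A fraction of $\BB$, depending only on
$n$ and $\kappa$, is so well separated that the witnesses are disjoint. By
\eqref{ruelle}, each edge of this subset costs a factor $q$, the expected number
of witnesses in a Poisson system of free paths with density $C\rho$.

Measure lengths in units of $\ell$. The Poisson system is then independent of
$\rho$, and the meeting distance is $1/\ell\to0$. By dominated convergence,
$q\to0$ as $\rho\to0$, provided that exact collisions have probability zero. At
times $0$ and $\pm T$ this is clear. At other times, a collision during one leg
of a polygon requires the projection of the relative position, on the plane
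orthogonal to the leg, to vanish. This projection is a planar Brownian bridge
plus an independent linear function, and so it does not hit the origin. Since
$\rho\to0$ before $n\to\infty$, \eqref{rare} follows.

By \eqref{entropy}, \eqref{laplace} and \eqref{rare}, the $\QQ$-expected number
of rough particles in $LB'$ is $o(N)$, and that of the edges in \eqref{rare} is
$o(\Lambda^3)$. The types are independent given the paths. Hence \eqref{counts}
follows from Lemma \ref{profile}.
\end{proof}

Together with Lemma \ref{profile}, \eqref{counts} shows that on average all but
$o(N)$ particles in $LB'$ are mobile and sit on good, unspoiled edges. It also
shows that on average only $o(\Lambda^3)$ sites are bad.

\subsection{Energy and current of the spins}

Expand $F_\eta=\sum_I\widehat F(I)\sigma^I$, where
$\sigma^I=\prod_{j\in I}\sigma_j$. Replacing the $\sigma_j$ by independent
standard Gaussian variables $t_j$ preserves the $L^2$ norm. We use the same
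symbol $F_\eta$ for the resulting polynomial. Define
\[
\dd_j=\partial/\partial t_j,\qquad\dd(u)=\sum_ju_j\dd_j,\qquad
\Gamma(u)=-i\big(\dd(u)-\dd(u)^*\big)
\]
for real vectors $u$. On functions of the spins, $\dd_j$ is half the difference
of the values at $\sigma_j=\pm1$. For a set $U$ of edges let $\NN_U$ be the sum
of $\dd_j^*\dd_j$ over the spins on $U$, and let $\NN$ be the sum over all spins.

The $\Gamma(u)$ commute. We regard them as random variables, by first drawing
$\eta$ from $\QQ$ and then using their joint spectral measure in the state
$F_\eta/\|F_\eta\|$. Expectations, of these and of other operators, are written
$\langle\,\cdot\,\rangle$. If $u$ is supported in $U$, then
\begin{equation}\label{GN}
\Gamma(u)^2\leq4\|u\|^2(\NN_U+1).
\end{equation}
We shall see that $\Gamma(u)$ is the circulation along the flow $u$. To relate it
to $\Psi$, define the rescaled density $\varrho_\Psi$ and current $\jj_\Psi$ by
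\[
\int h\varrho_\Psi=\langle\Psi|h(x_1/L)\Psi\rangle,\qquad
\int Y\cdot\jj_\Psi=L\im\langle\Psi|Y(x_1/L)\cdot\nabla_1\Psi\rangle .
\]

\begin{lem}[Comparison of energy and current]\label{compare}
We have
\begin{equation}\label{number}
\langle\NN\rangle\leq C\ell^2\Delta .
\end{equation}
Suppose that $\Delta\leq MN/L^2$ with $M$ fixed. Let $Y$ be a smooth vector field
supported in $B$, and let $Y_e$ be its component along $e$, evaluated at an
endpoint divided by $\Lambda$. Put $u^Y_j=Y_e/(n_e\Lambda^2)$ for the spins on
$e$. Then
\begin{equation}\label{current}
\int\varrho^{-1}Y\cdot\jj_\Psi=\langle\Gamma(u^Y)\rangle+o(1).
\end{equation}
\end{lem}

\begin{proof}
For a mobile particle $j$, let $s_j$ be the first fresh point in the other of its
two cells, and let $X_0^j$ be $X_0$ with $z_j$ replaced by $s_j$. Put
\[
D_j=\tfrac12\sigma_j\big(F(X_0)-F(X_0^j)\big)
\]
if the polygon between $z_j$ and $s_j$ is clear, and $D_j=0$ otherwise. On a good
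edge it is clear. Flipping $\sigma_j$ moves the last used entry of the list, and
not necessarily $z_j$, to $s_j$. By Lemma \ref{spins} we may exchange these two
entries. Hence, on good edges, $\dd_jF$ can be replaced by $D_j$ in the
expectations of $|\dd_jF|^2$ and $\overline F\dd_jF$.

Now integrate out the fresh points other than $s_j$, and fix everything except
$z_j$ and $s_j$. The point $s_j$ is uniform in its cell. The density of $z_j$ on
$R_e$ is proportional to a Boltzmann factor $\mathcal W(z)\leq1$, which equals 1
along clear polygons. By \eqref{polygon} and Cauchy-Schwarz, the integral of
$|D_j|^2$ is at most $C\ell^2\Av_{R_e}\mathcal W|\nabla_jF|^2$. Summing over $j$
and using \eqref{dir} gives \eqref{number}.

In the same way, the integral of $\overline FD_j$ is the average over $s,s'$ of
\begin{equation}\label{first}
\mathbf 1(\text{clear})\ \tfrac14\,\overline{\big(F(s)+F(s')\big)}
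\int_{[s,s']}\nabla_jF\cdot dy ,
\end{equation}
while that of $\ell\tau_e(z_j)\overline F(\nabla_jF)_e$ is the average of
\begin{equation}\label{second}
\tfrac12\int_{[s,s']}\mathcal W\,\overline F\,\nabla_jF\cdot dy .
\end{equation}
For clear polygons, \eqref{first} and \eqref{second} differ by at most
$(\int|\nabla_jF||dy|)^2$. Their total contribution to the difference is thus
$O(\ell^2\Delta)$. The other polygons contribute at most
$C\ell\,\EE\sum_j|F||\nabla_jF|$, with $j$ running over the particles on spoiled
edges. For any random set $\mathcal J$ of particles with $\EQ|\mathcal J|=o(N)$
we have
\begin{equation}\label{CS}
\frac LN\,\EE\sum_{j\in\mathcal J}|F||\nabla_jF|\leq
\frac LN\,(2\Delta\,\EQ|\mathcal J|)^{1/2}=o(1),
\end{equation}
and, by the proof of \eqref{number}, the same holds with $|D_j|/\ell$ in place of
$|\nabla_jF|$.

If $e(j)$ denotes the edge picked by $j$ in Step 1, the left side of
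\eqref{current} equals
\[
\frac{6L}N\,\EE\sum_j\tau_{e(j)}(z_j)\,(\varrho^{-1}Y)_{e(j)}(z_j/L)\,
\im\overline F(\nabla_jF)_{e(j)} .
\]
By \eqref{counts} and Cauchy-Schwarz as in \eqref{CS}, we may keep only the
mobile particles and replace $\varrho^{-1}Y$ by $nY_e/(3n_e)$. We then replace
$\tau_e\overline F(\nabla_jF)_e$ by $\overline FD_j/\ell$, at a cost
$O(L\ell\Delta/N)+o(1)=o(1)$, and drop the edges that are not good. What remains
is $2\,\EE\im\overline F\dd(u^Y)F=\langle\Gamma(u^Y)\rangle$.
\end{proof}

\section{Long Range Estimates}

\subsection{Routes}

Let $\Xi$ be either a lattice segment in $B$, parallel to an axis and of given
length $d\leq r$, or the oriented boundary of a lattice square in $B$ of side
$r$. We give each position of $\Xi$ the weight $\Lambda^{-3}$. Statements `in
probability' refer to the product of this weight with $\QQ$. Let $m$ be a fixed
number, larger than a suitable constant $m_0$. The {\it tube} $U$ of $\Xi$ is the
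set of edges within distance $w$ of $\Xi$, where
\begin{equation}
w=(mr/n)^{1/2}.
\end{equation}
Since $U$ has at most $Crw^2$ edges, \eqref{number} and \eqref{budget} give
\begin{equation}\label{tube}
\Lambda^{-3}\sum_{\Xi}\langle\NN_U\rangle\leq Cm\delta .
\end{equation}

A {\it route} is a self-avoiding path of good edges in $U$ with the same
endpoints as $\Xi$, together with one chosen spin on each of its edges. For a
square, it is a closed chain of four edge-disjoint paths of this kind. We encode
a route by the vector $g$ with $g_j=\pm1$ on the chosen spins, according to the
orientation of the path, and $g_j=0$ elsewhere. If $\sigma=-g$ on $\supp g$, each
chosen particle sits at the beginning of its edge. If $\sigma=g$ on $\supp g$, it
sits at the end.

\begin{prop}[Random routes]\label{routes}
There is a measure $\sE$ on routes, of mass at most 1 and depending only on $\Xi$
and $\eta$, such that for every fixed $k$
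\begin{equation}\label{fock}
\sup_{|I'|\leq k}\ \sum_I2^{|I|}
\Big(\sE\big[g^I;\ \supp g\cap I'=\emptyset\big]-u^I\Big)^2\longrightarrow0
\end{equation}
in probability. Here $I,I'$ are sets of spins, and $u=u^\Xi$ satisfies
$\|u\|^2\leq C/m$. It has the form $u_j=\bar\chi_e/n_e$ for the spins on $e$,
where $\bar\chi$ is a deterministic flow in $U$ that moves with $\Xi$. For a
square, $\bar\chi$ is the signed sum of the flows of the four sides. For a
segment, the sum of $\bar\chi_e$ over the edges of one direction in a cross
section is $1$ for the direction of $\Xi$ and $0$ for the other two, and the sum
of $|\bar\chi_e|$ is at most $1$.
\end{prop}

The proof is in Appendix B. The point is that the average over routes of
$\prod_j(1+g_j\dd_j)$ behaves like the translation $e^{\dd(u)}$, although each
route has at least $d$ steps and $d$ may be arbitrarily large.

\subsection{Open routes and coherence}

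For $s\in LD$ define the vector
\[
\psi(s)=L^{3/2}\varrho(s/L)^{-1/2}\,\Psi(s,\cdot)\in L^2(\R^{3N-3}).
\]
By Lemma \ref{profile}, its norm is close to 1 on average.

\begin{prop}[Coherence at the scale $r$]\label{coherence}
Let $\delta\leq m_0^{-3/2}$. Fill $LB$ with as many disjoint blocks of $r^3$
cells as possible, and suppose that there is at least one. Then
\begin{equation}\label{coh}
\Av_{\rm blocks}\ \Av_{s,s'\in\,{\rm block}}\|\psi(s)-\psi(s')\|^2
\leq C\delta^{1/3}+o(1).
\end{equation}
\end{prop}

\begin{proof}
Two cells of a block are joined by three segments parallel to the axes. By the
triangle inequality it suffices to bound
\begin{equation}\label{onestep}
\Lambda^{-3}\sum_\Xi\ \Av_{s\in Q_x,\,s'\in Q_y}\|\psi(s)-\psi(s')\|^2
\end{equation}
for segments $\Xi=[x,y]$ of any given length $1\leq d\leq r$. (A step of length
zero is handled through a neighboring cell.) We may replace $\varrho(s/L)$ and
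$\varrho(s'/L)$ by $\varrho_x$ and $\varrho_y$.

\medskip
\textit{Step 1 (A coupling):} Suppose that $x$ and $y$ are not bad. Draw a route
$g$ and independent spins off $\supp g$. Complete them to $\sigma^-$ by $-g$, and
to $\sigma^+$ by $g$. This defines a measure on pairs $(\sigma^-,\sigma^+)$,
whose marginals have the densities
\[
f_\pm(\sigma)=\sE\prod_j(1\pm g_j\sigma_j).
\]
By \eqref{fock} with $k=0$,
$\|f_\pm-1\|_2^2\leq2(e^{\|u\|^2}-1)+o(1)\leq C/m+o(1)$ in probability. Restrict
the measure to the pairs with $f_-(\sigma^-)\leq2$ and $f_+(\sigma^+)\leq2$. The
mass removed is at most $2\sum_\pm\|f_\pm-1\|_2^2$. The new marginals $f'_\pm$
therefore satisfy
\begin{equation}\label{trunc}
0\leq f'_\pm\leq2,\qquad\|f'_\pm-1\|_1\leq Cm^{-1/2}+o(1)\quad\text{in probability.}
\end{equation}

The occupation numbers of $\sigma^-$ and $\sigma^+$ agree, except that the first
has one more particle at $x$ and the second one more at $y$. The two
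configurations at time 0 are thus $X\cup\{s\}$ and $X\cup\{s'\}$, with a common
$X$ and with $s\in Q_x$, $s'\in Q_y$. Integrating over $\eta$ with respect to
$\PP$ we obtain a measure $\pi$ on triples $(X,s,s')$. Put $F_-=F(s,X)$ and
$F_+=F(s',X)$. Let $F_U$ be the average of $F_\eta$ over the spins in the tube.
It has the same value at $\sigma^-$ and $\sigma^+$, and
$\EE|F-F_U|^2\leq\langle\NN_U\rangle$. Hence
\begin{equation}\label{pi1}
\int|F_--F_+|^2d\pi\leq8\langle\NN_U\rangle .
\end{equation}

\textit{Step 2 (The marginals):} In terms of $\sigma^-$, the point $s$ is the
last used entry at $x$ and $s'$ is the first fresh point at $y$. Let $\nu_-$ be
the measure on triples produced by this rule from $\PP$, restricted to the event
that $x,y$ are not bad and $Q_x$ contains a mobile particle. Since
$|f'_--1|\leq1$, we get
\begin{equation}\label{pi2}
\int|F_-|^2\,d|\nu_--\pi|\leq2\langle\NN_U\rangle+2\,\EQ\|f'_--1\|_1 .
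\end{equation}
By Lemma \ref{spins}, $\nu_-$ is unchanged if $s$ is instead chosen uniformly
among the mobile particles in $Q_x$. Compare this with the measure $\hat\nu_-$
obtained by giving the weight $1/(n\varrho_x)$ to every particle in $Q_x$, with
no restriction on $\eta$. Its density is $L^3\ell^{-6}\varrho_x^{-1}\Phi(s,X)^2$.
If $N'_x$ is the number of static particles in $Q_x$, then
\begin{equation}\label{pi3}
\int|F_-|^2\,d|\hat\nu_--\nu_-|\leq
\EQ\Big[\mathbf 1(x\text{ or }y\text{ bad})
+\frac{|N_x-n\varrho_x|+2N'_x}{n\varrho_x}\Big].
\end{equation}
This is $o(1)$ on average over $\Xi$, by Lemmas \ref{profile} and \ref{peierls}.
The same estimates hold for $F_+$ and the corresponding measure $\hat\nu_+$.

\medskip
\textit{Step 3 (Conclusion):} The summand in \eqref{onestep} is
$\int|F_-\sqrt{d\hat\nu_-}-F_+\sqrt{d\hat\nu_+}|^2$. Since
$(\sqrt\alpha-\sqrt\beta)^2\leq|\alpha-\beta|$, it is at most
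\[
3\int|F_--F_+|^2d\pi+3\sum_\pm\int|F_\pm|^2\,d|\hat\nu_\pm-\pi| .
\]
By \eqref{tube} and \eqref{trunc}--\eqref{pi3}, the expression \eqref{onestep} is
bounded by $Cm\delta+Cm^{-1/2}+o(1)$. We choose $m=\delta^{-2/3}$.
\end{proof}

\subsection{Closed routes and irrotational flow}

\begin{lem}[Circulation around a square]\label{quant}
For squares $\Xi$,
\begin{equation}
\Lambda^{-3}\sum_\Xi\big\langle1-\cos\Gamma(u^\Xi)\big\rangle\leq C/m+o(1).
\end{equation}
\end{lem}

\begin{proof}
For a closed route, $\sigma^-$ and $\sigma^+$ have the same occupation numbers,
so $F_\eta(\sigma^-)=F_\eta(\sigma^+)$. In terms of coefficients this says that
\[
\sum_{|I|\ {\rm odd},\ I\cap I'=\emptyset}\widehat F(I\cup I')\,g^I=0
\qquad\text{whenever }I'\cap\supp g=\emptyset .
\]
The same sum with $u^I$ in place of $g^I$ is the coefficient of $t^{I'}$ in
$\sinh(\dd(u))F_\eta$. Average the displayed identity with $\sE$, subtract, and
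apply Cauchy-Schwarz with the weights $2^{\pm|I|}$. Since
$\sum_{i\leq k}\binom bi2^{i-b}\leq2^k$ for every $b$, we find that the square of
\begin{equation}\label{sinh}
\big\|\mathbf 1(\NN_U\leq k)\sinh(\dd(u))F_\eta\big\|\,\big/\,\|F_\eta\|
\end{equation}
is at most $2^k$ times the left side of \eqref{fock}. Thus \eqref{sinh} tends to
zero in probability for every $k$. By \eqref{tube}, the expectation of $\NN_U$ in
the normalized $F_\eta$ is bounded in probability.

It remains to prove the following deterministic statement. Let a sequence of unit
vectors have bounded expectation of $\NN_U$, let $\|u\|\to\alpha$ along it, and
let \eqref{sinh} tend to zero for all $k$. Then the limit inferior of the
expectation of $\cos\Gamma(u)$ is at least $e^{-\alpha^2}$.

Put $b=\dd(u)/\|u\|$, so that $\NN_U=b^*b+\NN'$ with $\NN'\geq0$ commuting with
$b$. The operator $\mathbf 1(b^*b\leq k)\sinh(\|u\|b)$ is bounded and norm
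continuous in $\|u\|$. Since $\NN'$ has bounded expectation, this operator
applied to the sequence tends to zero. Along a subsequence, the reduced density
matrices of the mode $b$ converge in trace norm. Let $f(t)$ be a normalized
eigenfunction of the limit with nonzero eigenvalue, and let $\mathbf E$ denote
the standard Gaussian expectation. All Hermite coefficients of
$f(t+\alpha)-f(t-\alpha)$ vanish. This function is in the Gaussian $L^{3/2}$
space, and so it is zero. Now $e^{i\Gamma(u)}$ translates the product of $f$ with
the square root of the Gaussian density by $2\alpha$. Its expectation in $f$ is
therefore
\[
e^{-\alpha^2/2}\,\mathbf E\,\overline{f(t-\alpha)}f(t+\alpha)
=e^{-\alpha^2}\,\mathbf E\,|f(t)|^2\cosh(\alpha t)\geq e^{-\alpha^2}.
\]
As $\alpha^2\leq C/m$, the lemma follows.
\end{proof}

Lemma \ref{quant} allows the circulation to be any multiple of $2\pi$. The next
lemma expresses the fact that a vortex has logarithmically divergent energy. Let
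$Y=\curl\zeta$, with $\zeta$ smooth and compactly supported in the interior of
$B$. For a function $\Gamma$ on the edges $\varepsilon$ of a cubic grid in $B$ of
spacing $(1+o(1))/J$, put
\[
\Theta=J^{-2}\sum_\varepsilon Y_\varepsilon\Gamma_\varepsilon ,
\]
where $Y_\varepsilon$ is the component of $Y$ along $\varepsilon$ at its initial
point.

\begin{lem}[No vorticity at bounded energy]\label{lattice}
For all $M',\eps>0$ and all sufficiently large $J$ there is $\tau>0$ with the
following property. If $\sum_\varepsilon\Gamma_\varepsilon^2\leq M'J$, and the
circulation of $\Gamma$ around every elementary square is within $\tau$ of
$2\pi\Z$, then $|\Theta|\leq\eps$.
\end{lem}

\begin{proof}
By compactness at fixed $J$ it suffices to take $\tau=0$. There is then a
function $\phi$ of modulus 1 on the vertices whose ratios along the edges are
$e^{i\Gamma_\varepsilon}$. As $J\to\infty$ its multilinear interpolations are
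bounded in $H^1$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$
on a cube containing $\supp\zeta$, to a function $\phi$ of modulus 1. Since
$J^{-2}\sum|\Gamma_\varepsilon-\sin\Gamma_\varepsilon|\leq M'/J$, we get
\[
\Theta\to\int\curl\zeta\cdot\im\overline\phi\nabla\phi
=\int\zeta\cdot\im(\nabla\overline\phi\times\nabla\phi).
\]
This is zero, because $\nabla\phi$ is $i\phi$ times a real vector.
\end{proof}

\begin{prop}[The flow is irrotational]\label{irrot}
Let $M\geq1$ and $\zeta\in C_c^\infty(D;\R^3)$. Then
\begin{equation}\label{irr}
\int\varrho^{-1}\curl\zeta\cdot\jj_\Psi\to0
\end{equation}
as $N\to\infty$ and then $\rho\to0$, uniformly for states with
$\langle\Psi|K\Psi\rangle\leq MN/L^2$.
\end{prop}

\begin{proof}
By a partition of unity we may assume that $\zeta$ is supported in the interior
of a cube $B$. Fix $J$ and $m\geq J^2$. Take $r=\lfloor\Lambda/J\rfloor$ and
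$\delta=M/J^2$ in \eqref{budget}. Consider the sublattice $r\Z^3$, shifted by an
independent uniform random lattice vector, and include this shift in
$\langle\,\cdot\,\rangle$. For its edges $\varepsilon$ in $B$ put
$\Gamma_\varepsilon=\Gamma(u^\varepsilon)$. By \eqref{GN} and \eqref{tube},
\begin{equation}\label{gridenergy}
\Big\langle\sum_\varepsilon\Gamma_\varepsilon^2\Big\rangle
\leq\frac Cm\,J^3(m\delta+1)\leq CMJ .
\end{equation}
In particular $\langle\Theta^2\rangle\leq CM$. By Lemma \ref{quant}, the
circulations around all elementary squares are within $m^{-1/4}$ of $2\pi\Z$,
except with probability $CJ^3m^{-1/2}+o(1)$. Given $\eps$, we choose first $M'$,
then $J$, and then $m$ large. Lemma \ref{lattice}, with \eqref{gridenergy} and
Markov's inequality, then gives $|\langle\Theta\rangle|\leq2\eps+o(1)$.

On the other hand, $\Theta$ is linear in the flows $u^\varepsilon$. Average over
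the shift and use the properties of $\bar\chi$ stated in Proposition
\ref{routes}. Since $Y$ varies by $O(1/J)$ along a tube, we obtain
\[
\langle\Theta\rangle=\langle\Gamma(u^Y+u')\rangle,\qquad
|u'_j|\leq C/(Jn\Lambda^2),
\]
with $u'$ supported in $B'$. Thus $\|u'\|^2\leq C/(J^2n\Lambda)$, and
\eqref{number} gives
$|\langle\Gamma(u')\rangle|\leq2\langle\NN\rangle^{1/2}\sup\|u'\|\leq C\sqrt M/J$.
The claim now follows from \eqref{current}.
\end{proof}

\subsection{The limit theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix a cube $B$ around the origin. For a small constant $\delta$, take
$r=\lfloor\Lambda\sqrt{\delta/M}\rfloor$. Then \eqref{budget} holds and a block
fits into $LB$. For each block consider the normalized orbital proportional to
$\varrho(\cdot/L)^{1/2}$ on that block. By \eqref{coh} and Lemma \ref{profile},
these orbitals together contain at least $cN$ particles, provided that we fix
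$\delta$ small, then $n$ large, and then take $\rho<\rho_0$ and
$r\geq r_1(\rho)$. The last condition holds if $L/\sqrt M\geq L_0(\rho)$. There
are at most $C(\Lambda/r)^3\leq CM^{3/2}$ blocks, which proves \eqref{law}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} for $A=0$]
Choose finitely many cubes $B$ whose interiors have a connected union $D'$, with
$\int_{D'}\varrho\geq1-\eps$. Apply Proposition \ref{coherence} to each of them,
with a single block. By the triangle inequality, the mean square oscillation of
$\psi$ over $LD'$ is at most $C(D')\delta^{1/3}+o(1)$. By Lemma \ref{profile},
$\int_{D'}\varrho\,\|\psi(L\,\cdot)\|^2\geq1-\eps-o(1)$. Finally,
$\langle\phi_0|\gamma\phi_0\rangle/N=\|\int_D\varrho\,\psi(L\,\cdot)\|^2$, and
the integral over $D\setminus D'$ has norm at most $\sqrt\eps$. Since $\eps$ is
arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}]
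Write $\mathcal E_A(\Psi)=(L^2/N)\langle\Psi|(H_A-\EQM(0))\Psi\rangle$. Then
\begin{equation}\label{expand}
\mathcal E_A(\Psi)=\mathcal E_0(\Psi)-2\int A\cdot\jj_\Psi+\int|A|^2\varrho_\Psi .
\end{equation}
This is nonnegative for every vector potential, by the diamagnetic inequality.
Hence, for every field $Y$,
\begin{equation}\label{jbound}
\Big|\int Y\cdot\jj_\Psi\Big|^2\leq\mathcal E_0(\Psi)\int|Y|^2\varrho_\Psi .
\end{equation}
If $\mathcal E_A(\Psi)$ is bounded, so is $\mathcal E_0(|\Psi|)$. Lemma
\ref{profile} then shows that $\int h\varrho_\Psi\to\int h\varrho$ for all
continuous $h$ with $|h|\leq C(1+V)$.

Take $S,\zeta,R$ from Lemma \ref{helm} and put
$\Psi'=e^{-i\sum_jS(x_j/L)}\Psi$, so that
$\mathcal E_A(\Psi)=\mathcal E_{A-\nabla S}(\Psi')$. If $\Psi'$ is the ground
state of $H_0$, which carries no current, we obtain the upper bound
\begin{equation}\label{ub}
\inf\mathcal E_A\leq\EGP(A)+\eps+o(1).
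\end{equation}
Now let $\Psi$ be any state with $\mathcal E_A(\Psi)\leq\EGP(A)+1$. By
\eqref{expand} and \eqref{jbound}, $\mathcal E_0(\Psi')$ is bounded. We have
$A-\nabla S=\varrho^{-1}\curl\zeta+R$. Proposition \ref{irrot} applies to the
first term and \eqref{jbound} to the second. Therefore
\begin{equation}\label{lb}
\mathcal E_A(\Psi)\geq\EGP(A)+\tfrac12\mathcal E_0(\Psi')-2\eps-o(1).
\end{equation}
The bounds \eqref{ub} and \eqref{lb} prove Theorem \ref{thm2}. For the states of
Theorem \ref{thm3} they give $\mathcal E_0(\Psi')\leq2\delta+6\eps+o(1)$. By the
case $A=0$, the state $\Psi'$ is then condensed in $\phi_0$, up to a fraction
that tends to zero with $\delta$ and $\eps$. So $\Psi$ is condensed in
$e^{iS(\cdot/L)}\phi_0$, and this function is within $\sqrt\eps$ of $\phi_A$.
\end{proof}

\begin{rem}[Faster rotation]\label{fast}
A ground state of $H_{\lambda A}$, with $1\leq\lambda\leq cL/L_0$, has
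$\mathcal E_{\lambda A}\leq C\lambda^2$ and $\int V\varrho_\Psi\leq C$. By
\eqref{expand} and \eqref{jbound} it has $\mathcal E_0\leq C\lambda^2$. Theorem
\ref{thm1} gives $\|\gamma\|\geq c\lambda^{-3}N$ at fixed density. At the
expected threshold for vortices this is $cN/(\ln N)^3$.
\end{rem}

\begin{rem}[Optimality of Theorem \ref{thm1}]\label{optimal}
Divide space into cubes of side $b\geq\xi$. For each cube take a function $h$
that equals 1 on it, vanishes outside the doubled cube, and has gradient
$O(1/b)$. Let $S$ be the sum of these functions with independent coefficients
uniform in $[0,2\pi]$. The mixture of the states $e^{i\sum_jS(x_j)}\Psi_0$ has
excitation energy $O(N/b^2)$, and $\gamma(x,y)=0$ for $|x-y|>Cb$. By \eqref{op2}
below, a ball of radius $Cb$ contains $O(\rho b^3)$ particles on average. Thus
$\|\gamma\|\leq C\rho b^3$, and $b=CL/\sqrt M$ matches \eqref{law}.
\end{rem}

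\section{Conclusions}

For a trapped gas of fixed small density, condensation is a consequence of low
energy alone. An excitation energy $MN/L^2$ leaves at least of the order of
$M^{-3/2}N$ particles in one orbital, however large the system is. For angular
velocities of order $L^{-2}$, GP theory gives the energy of rotation and the
condensate wave function, with errors that are uniform in the thermodynamic limit
and vanish with the density.

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{lem}{0}
\section*{Appendix A}

Here we prove Theorem \ref{poisson}. Let $E_k$ be the ground state energy of $k$
particles in the same trap, with $A=0$. Fix $\eps>0$ such that $V\leq\mu-3\eps$
on $B'$. As in \cite[Sect.~3.2]{LSY}, the starting point is a bound on the
chemical potential.

\begin{lem}[Chemical potential]\label{chem}
For $0\leq k\leq N$,
\[
E_{N-k}\geq E_N-C\rho k,\qquad E_{N+k}\geq E_N+(\mu-\eps)\rho k .
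\]
\end{lem}

\begin{proof}
For the first bound, add particles one at a time in a fixed smooth orbital of
size $L$. For the second, let $\Psi_l$ be the ground state of $l$ particles, with
$N<l\leq2N$. Let $h$ be a smooth function of $x_1/L$ that equals 0 where
$V\leq\mu-\eps/2$ and 1 where $V\geq\mu-\eps/4$. By homogeneity, the $l$-particle
Hamiltonian has the form \eqref{ham} with a density in $[\rho,2\rho]$ and a length
at least $L$. Hence $\|h\Psi_l\|\geq c$ by Lemma \ref{profile}. The energy of
$h\Psi_l$ is at most $E_l\|h\Psi_l\|^2+C/L^2$, and at least
$(E_{l-1}+(\mu-\eps/2)\rho)\|h\Psi_l\|^2$.
\end{proof}

Call a positive integrable function $f$ {\it slow} if $|\nabla f|\leq f/\xi$, and
write $\mathbf f=\sum_jf(x_j)$. For $1\leq s\leq\xi$, divide space into cubes $Q$
of side $s$, with occupation numbers $N_Q$ and with $f_Q=\sup_Qf$, and put
\[
\mathcal P_s=s^{-3}\sum_Qf_QN_Q^2 .
\]
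Let $\kappa(x)$ be the probability density proportional to
$e^{-\sqrt\eps|x|/\xi}$. We may assume $\eps\leq1$, so that $\kappa$ is slow.

\begin{lem}[Local energy inequalities]\label{local}
If $f\leq1$ is slow, then
\begin{gather}
c\,\mathcal P_s\leq K+C(\rho+s^{-3})\,\mathbf f ,\label{op1}\\
c\rho\,\mathbf f\leq K+C\rho^2\textstyle\int f .\label{op2}
\end{gather}
If $f=\kappa*\mathbf 1_G$ with $G\subset LB'$, then also
\begin{equation}\label{op3}
c\rho^2|G|\leq K+C\rho\,\mathbf f .
\end{equation}
\end{lem}

\begin{proof}
For a normalized function $\varphi$ and a set $\mathcal J$ of labels put
\[
\varphi_{\mathcal J}=\varphi\prod_{j\in\mathcal J}(f(x_j)/2)^{1/2}
\prod_{j\notin\mathcal J}(1-f(x_j)/2)^{1/2}.
\]
The energy of the particles outside $\mathcal J$ in $\varphi_{\mathcal J}$ is at
least $(E_N-C\rho|\mathcal J|)\|\varphi_{\mathcal J}\|^2$. Sum this over
$\mathcal J$ and use
\[
\big|\nabla\big((1-f/2)^{1/2}\varphi\big)\big|^2
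\leq(1-f/4)|\nabla\varphi|^2+C\rho f|\varphi|^2 .
\]
The result is
\[
\langle\varphi|(K+C\rho\,\mathbf f)\varphi\rangle\geq\frac14\sum_j\int f(x_j)
\Big(|\nabla_j\varphi|^2+\sum_{i\neq j}v(x_i-x_j)|\varphi|^2\Big).
\]
Lemma \ref{cube}, applied in each cube $Q$, gives \eqref{op1}. Taking $s=\xi$ and
completing the square in $N_Q$ gives \eqref{op2}.

For \eqref{op3}, add particles in the orbital $(f/|G|)^{1/2}$. Their number $k$ is
one of the two integers nearest to $\theta\rho|G|$, chosen at random with this
mean. Here $\theta$ is a small constant, so that $k\leq N$. For large $L$ we have
$\int fV(\cdot/L)\leq(\mu-2\eps)|G|$. The mean increase of the energy is thus at
most
\[
\theta\rho^2|G|\big(\eps/4+\mu-2\eps+\theta\|v\|_1/2\big)+C\theta\rho\,\mathbf f .
\]
By Lemma \ref{chem}, the mean of the new energy is at least
$E_N+(\mu-\eps)\theta\rho^2|G|$.
\end{proof}

\begin{proof}[Proof of \eqref{ruelle}]
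Let $h$ be bounded and slow, and let $f=\frac12\ln(1+h)$. Then
$|\nabla f|\leq\min(f,1)/\xi$. For $\varphi_s=e^{s\mathbf f}e^{-s\xi^2K}\Phi'$,
$0\leq s\leq1$, we have
\[
\tfrac12\tfrac d{ds}\|\varphi_s\|^2\leq
\langle\varphi_s|(2\mathbf f-\xi^2K)\varphi_s\rangle .
\]
Apply \eqref{op1} to $\min(f,1)$, with cubes of side $\xi$, and complete the
square in $N_Q$. This bounds the operator in parentheses by
$C\rho\int(f+f^2)\leq C\rho\int h$. Hence $\Phi''=e^{-\xi^2K}\Phi'$ satisfies
\begin{equation}\label{gen}
\int(\Phi'')^2\prod_j(1+h(x_j))\leq e^{C\rho\int h}.
\end{equation}

Let $\rho_k$ be the $k$-particle density of $\Phi''$, including the factor
$N!/(N-k)!$, and let $p_t$ be the heat kernel. We have $p_{\xi^2}\leq C\kappa$.
Given $y_1,\dots,y_k$, take $h=\rho^{-1}\sum_i\kappa(y_i-\cdot)$. The permanent of
a nonnegative matrix is at most the product of its column sums, so
\[
\sum_{j_1,\dots,j_k\ {\rm distinct}}\ \prod_i\kappa(y_i-x_{j_i})
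\leq\rho^k\prod_j(1+h(x_j)).
\]
By \eqref{gen} and Jensen's inequality,
\begin{equation}\label{smoothed}
p_{\xi^2}^{\otimes k}*\sqrt{\rho_k}\leq
\big(p_{\xi^2}^{\otimes k}*\rho_k\big)^{1/2}\leq(C\rho)^{k/2}.
\end{equation}
On $[-3\xi^2,3\xi^2]$ the measure $\PP$ has the boundary weights $\Phi''$. Drop all
potential energy that involves the $k$ selected particles. By Lemma \ref{chem},
the propagator of the others, including the factor $e^{6\xi^2E_N}$, has norm at
most $C^k$. The left side of \eqref{ruelle} is therefore at most $C^k$ times the
integral of $Z$ over $k$ free paths with weights $\sqrt{\rho_k}$ at both ends.
Integrating over the outer time intervals of length $\xi^2$ and using
\eqref{smoothed} gives the claim.
\end{proof}

\begin{proof}[Proof of \eqref{holes}]
Put $\lambda=-\ln\EE e^{-N_G}$, and let $\EE'$ refer to the probability measure
$e^{\lambda-N_G}\PP$. By Jensen's inequality,
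\begin{equation}\label{ent2}
\EE'Z+\EE'N_G\leq\lambda+\ln\EE e^Z
\end{equation}
for every $Z$. We assume that $\lambda\leq\theta\rho|G|$, with $\theta$ a small
constant, and show that $\EE'N_G\geq c\rho|G|$. By \eqref{ent2} with $Z=0$, this
proves \eqref{holes}.

\medskip
\textit{Step 1 (Averaged bounds):} Let $f=\kappa*\mathbf 1_G$. If $w\leq K$ is a
multiplication operator, the Feynman-Kac formula gives
$\EE\exp\int w(X_t)dt\leq1$ over any time interval, and so
$\EE'\int w(X_t)dt\leq\lambda$. Let $\Av_t$ be the average over
$\xi^2\leq t\leq2\xi^2$. Lemma \ref{local} yields
\begin{gather}
c_1\rho|G|\leq\Av_t\EE'\,\mathbf f(X_{-t})\leq C\rho|G|,\label{av1}\\
\xi^{-2}\int_{-2\xi^2}^{2\xi^2}\EE'\,\mathcal P_s(X_t)\,dt
\leq C(\rho+s^{-3})\rho|G|.\label{av2}
\end{gather}
Define a measure $\nu$ on $(t,\omega,j,y)$ by
$\Av_t\EE'\sum_j\int_G\kappa(\omega_j(-t)-y)\,dy$. By \eqref{av1} its mass is at
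least $c_1\rho|G|$. Call $(t,\omega,j,y)$ {\it eligible} if both $\omega_j(\pm t)$
are within $b\xi$ of $y$. The ineligible part is a sum over $j$ of a function of
$\omega_j$ bounded by 1, whose $W$-integral is small compared to $|G|$ for large
$b$. By \eqref{laplace} and \eqref{ent2}, it has mass at most $c_1\rho|G|/4$ if $b$
is large and $\theta$ is small. We fix $b$ and $\theta$.

\medskip
\textit{Step 2 (Moving one particle):} Under $\EE'$, given everything else, the law
of $\omega_j$ on $(-t,t)$ is at least $e^{-1}$ times that of a Brownian bridge
multiplied by its Boltzmann factor. In the eligible case, the density of the
midpoint of the bridge at $y$ is at least $c\kappa(\omega_j(-t)-y)$. Given the
midpoint, the bridge has a density bounded by $Cp_{4\tau}$, centered at the nearest
of the three pinned points, where $\tau$ is the distance in time to that point.
Jensen's inequality gives
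\begin{equation}\label{switch}
\EE'N_G\geq c\int_{\rm eligible}e^{-C(1+h^-+h^0+h^+)}\,d\nu ,
\end{equation}
where
\begin{align*}
h^\pm&=\sum_i\int_0^{\xi^2}(v*p_{4\tau})
\big(\omega_j(\pm t)-\omega_i(\pm(t-\tau))\big)\,d\tau,\\
h^0(y)&=\sum_i\int_{-\xi^2}^{\xi^2}(v*p_{4|\tau|})\big(y-\omega_i(\tau)\big)\,d\tau .
\end{align*}

\textit{Step 3 (The cost is bounded):} With $s=\max(1,\sqrt\tau)$ we have
$v*p_{4\tau}\leq Cs^{-3}e^{-|x|^2/Cs^2}$. By Cauchy-Schwarz on cubes of side $s$,
any two configurations $X,X'$ satisfy
\[
\sum_{i,j}f(x_j)\,(v*p_{4\tau})(x_j-x'_i)\leq C\mathcal P_s(X)+C\mathcal P_s(X').
\]
In the eligible case $\kappa(\omega_j(-t)-y)\leq C\kappa(\omega_j(t)-y)$. Since
$\int_0^{\xi^2}(\rho+s^{-3})d\tau\leq C$, \eqref{av2} gives
$\int_{\rm eligible}h^\pm d\nu\leq C\rho|G|$.

Next, $\rho\int_Gh^0$ is a sum of bounded functions of single paths, with
$W$-integral $O(|G|)$. So $\EE'\int_Gh^0\leq C|G|$, by \eqref{laplace} and
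\eqref{ent2}. Also
$\int_G(\sum_j\kappa(x_j-y))^2dy\leq C\mathcal P_\xi(X)$. By Cauchy-Schwarz and
\eqref{av2}, $\int\sqrt{h^0}\,d\nu\leq C\rho|G|$.

Hence $h^-+h^0+h^+\leq C$ on an eligible set of mass at least $c_1\rho|G|/2$, and
\eqref{switch} gives $\EE'N_G\geq c\rho|G|$.
\end{proof}

\setcounter{section}{2}
\setcounter{equation}{0}
\section*{Appendix B}

Here we prove Proposition \ref{routes}. All lengths are in lattice units.

\medskip
\textit{Step 1 (Exceptional sites):} Let $\beta$ be the set of bad sites. By
\eqref{dir} and Markov's inequality, the event $|F(X_0)|^2>e^{n\hh}$ has
$\QQ$-probability at most $2/n$. Let $\QQ'$ be the restriction of $\QQ$ to its
complement. By Lemma \ref{peierls}, with a new $p=o(1)$,
\begin{equation}\label{pre}
\QQ'(\BB\subset\beta)\leq e^{n\hh}p^{|\BB|}\qquad\text{for all }\BB .
\end{equation}
We remove the prefactor by the method of spread approximations \cite{KZ}. Let
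$\Omega$ be a set of values of $\beta$ with $\QQ'(\Omega)\geq1/n$. Choose a maximal
set $\mathcal X$ of sites such that $\Omega'=\Omega\cap\{\mathcal X\subset\beta\}$
has $\QQ'(\Omega')\geq(2p)^{|\mathcal X|}\QQ'(\Omega)$. Then
$|\mathcal X|\leq2n\hh$ by \eqref{pre}, and by maximality
\begin{equation}\label{spread}
\QQ'(\BB\subset\beta\setminus\mathcal X\mid\Omega')\leq(2p)^{|\BB|}
\qquad\text{for all }\BB .
\end{equation}
Remove $\Omega'$ from $\Omega$ and repeat, starting from the set of all values,
until the remaining mass is less than $1/n$. In this way $\mathcal X$ becomes a
function of $\eta$. For the remaining values we put $\sE=0$. It suffices to prove
\eqref{fock} under the conditional measures in \eqref{spread}, uniformly. We write
$\EE''$ for the corresponding expectation.

\medskip
\textit{Step 2 (Base paths):} We use a variant of the unpredictable paths of
\cite{BPP,HM}. Let $\Xi$ run from $0$ to $(d,0,0)$. Let each coordinate of
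$Y_t\in\Z^2$, $0\leq t\leq d$, be the integer nearest to an independent copy of
\[
\frac1{100}\sum_{k,i}2^{3k/4}\,\zeta_{k,i}\,\big[1-|2^{-k}t-i|\big]_+ .
\]
The $\zeta_{k,i}$ are independent and uniform in $[-1,1]$. The sum is over
$k\geq0$ with $2^{3k/4}\leq w$, and over those $i$ for which the tent is supported
in $[0,d]$. The sum vanishes at both ends, has slope less than $1/7$, and is less
than $w/40$ in absolute value. The {\it base path} goes from $(t-1,Y_{t-1})$ to
$(t,Y_{t-1})$ and then, in at most two steps, to $(t,Y_t)$. These edges form its
$t$-th cross section. Let $\chi^0$ be its unit flow and $\bar\chi=\sE\chi^0$. The
properties of $\bar\chi$ listed in the proposition hold by the symmetry
$Y\to-Y$. For a square we use independent base paths on the four sides.

A tilde denotes an independent copy. Put $o_t=e^{-|Y_t-\widetilde Y_t|}$ and
$O=\sum_to_t$. Condition on all variables whose tents begin before time $s$. At
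$t>s$ there is an unconditioned tent of height at least $\frac12$ at every scale
with $2^{k+1}\leq l:=\min(t-s,d-t)$ and $2^{3k/4}\leq w$. The conditional
expectation of $o_t$ is therefore at most $C(1+l)^{-3/2}+Cw^{-2}$. Its sum over
$t\geq s$ is at most
\[
\Sigma:=C(1+r/w^2)\leq Cn/m .
\]
Expanding in ordered times gives $\sE O^k\leq k!\,\Sigma^k$. Hence
\begin{equation}\label{khas}
\sE O\leq Cn/m,\qquad\sE\,e^{C_2O/n}\leq2
\end{equation}
for any given constant $C_2$, provided that $m_0$ is large enough.

For two flows put $X(\chi,\chi')=\sum_{e\ {\rm good}}\chi_e\chi'_e/n_e$. Given
$\eta$, the variable $X(\chi^0,\widetilde\chi^0)$ has mean $\|u\|^2$, and so
$\|u\|^2\leq C/m$. The contribution of the $t$-th cross section is at most
$Co_t/n$. Cross sections more than $5w^{4/3}$ apart are independent. The
conditional bound above then shows that
\begin{equation}\label{var}
\operatorname{Var}X(\chi^0,\widetilde\chi^0)\leq Cn^{-2}\Sigma\,(1+w^{-2/3})=o(1).
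\end{equation}

\textit{Step 3 (Detours):} A {\it cluster} is a component of
$\beta\setminus\mathcal X$, with sites adjacent when their maximum-norm distance is
1. By \eqref{spread}, a given site belongs to a cluster of size at least $k$ with
probability at most $(Cp)^k$. We declare {\it failure} in the following cases.
\begin{itemize}
\item A cluster of some size $k$ lies within distance $C_3k$ of an end or corner of
$\Xi$. Here $C_3$ is a large constant.
\item A base path meets a cluster of size larger than $(\ln r)^2$.
\item A base path comes within distance $3(\ln r)^2$ of $\mathcal X$.
\end{itemize}
The first two have probability $o(1)$. After summation over the positions of $\Xi$,
the third has weight at most $Cr(\ln r)^6n\hh/\Lambda^3$. This tends to zero as
$r\to\infty$, because $\hh\leq C\delta\ell\Lambda^3/r^2$.

The exterior boundary of a finite cluster consists of the sites adjacent to it that
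are connected to infinity in its complement. It is connected by nearest neighbor
edges \cite{T}. In the absence of failure, follow the base path. On reaching a
cluster, pass along its exterior boundary to the point just after the last visit of
the base path to this cluster, and continue. Finally erase loops. The resulting
path $\chi$ lies in $U$ and contains no bad site. Near a corner of a square the base
paths of different sides separate linearly. By the first condition, paths belonging
to different sides are therefore edge-disjoint, also when they come from independent
copies. On each edge of $\chi$ choose a spin uniformly. This defines $g$, and $\sE$
is its law restricted to the event that there is no failure.

\medskip
\textit{Step 4 (Overlaps):} Let $\chi'$ be $\chi$ or $\chi^0$, and let
$\widetilde\chi'$ be $\widetilde\chi$ or $\widetilde\chi^0$. Expectations involving
$\chi$ or $\widetilde\chi$ are restricted to the absence of failure. It suffices to
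consider one side.

Join clusters at distance at most 2 into {\it blobs}. An edge shared by $\chi'$ and
$\widetilde\chi'$ is either shared by the base paths, or is adjacent to a blob that
comes within distance 1 of both base paths. A set that can be such a blob, and is
near $(t,Y_t)$, has size at least $c|Y_t-\widetilde Y_t|$. Distinct blobs are
disjoint. So \eqref{spread} gives, for $\lambda\leq1$,
\begin{align*}
\EE''e^{\lambda|\chi'\cap\widetilde\chi'|}
&\leq e^{C\lambda O}\exp\Big(\sum_{\mathcal C}
\big(e^{C\lambda|\mathcal C|}-1\big)(2p)^{|\mathcal C|}\Big)\leq e^{C'\lambda O},
\end{align*}
where $\mathcal C$ runs over the possible blobs near both base paths. By
\eqref{khas},
\begin{equation}\label{UI}
\EE''\sE\exp\Big(\frac{10\,|\chi'\cap\widetilde\chi'|}{c_0n}\Big)\leq C .
\end{equation}

Let $k_t$ be the largest size of a cluster that is met by one of the two base paths
and has a site with first coordinate within 3 of $t$. Put $k_t=0$ if there is none.
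If $k_t=0$, both paths agree with their base paths in the $t$-th cross section. In
general they stay within distance $Ck_t$ of them there. Since $k_t\geq k\geq1$ has
probability at most $(Cp)^k$, we get
\begin{equation}\label{L1}
\EE''\sE\big|X(\chi',\widetilde\chi')-X(\chi^0,\widetilde\chi^0)\big|
\leq C\sqrt p\;\sE O/n=o(1).
\end{equation}

\textit{Step 5 (Conclusion):} Consider first $I'=\emptyset$. Expanding the square
and averaging over the chosen spins, the sum in \eqref{fock} becomes
\[
\sE\prod_e\Big(1+\frac{2\chi_e\widetilde\chi_e}{n_e}\Big)
-2\,\sE\prod_e\Big(1+\frac{2\chi_e\bar\chi_e}{n_e}\Big)+\prod_j(1+2u_j^2).
\]
The logarithms of the three products are $2X(\chi,\widetilde\chi)$,
$2X(\chi,\bar\chi)$ and $2\|u\|^2$, up to errors that tend to zero in probability,
since $n_e\geq c_0n$. The second of these is the average of
$2X(\chi,\widetilde\chi^0)$ over $\widetilde\chi^0$. By \eqref{var} and \eqref{L1},
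the first two differ from $2\|u\|^2$ by $o(1)$ in probability. By \eqref{UI} and
Jensen's inequality the products are uniformly integrable. As failure has
probability $o(1)$, the whole expression tends to zero in probability.

Finally let $|I'|\leq k$. The event $\mathcal H$ that $\supp g$ meets $I'$ has
measure at most $k/(c_0n)$. With $Z=|\supp g\cap\supp\widetilde g|$, Cauchy-Schwarz
gives
\[
\sum_I2^{|I|}\big(\sE[g^I;\mathcal H]\big)^2
\leq\sE\big[3^Z;\mathcal H\cap\widetilde{\mathcal H}\big]
\leq\frac k{c_0n}\big(\sE\,9^Z\big)^{1/2}.
\]
The last factor does not depend on $I'$. It is bounded in probability by \eqref{UI},
because $\sE\,9^Z\leq\sE\exp(8|\chi\cap\widetilde\chi|/c_0n)$. This proves
\eqref{fock}. \qed

\end{document}
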